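\documentclass[twoside]{article}

\usepackage{amsfonts,amsthm,amsmath,amssymb}

\title{\bf On the greatest height and speed of periodic travelling water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Om}{\Omega}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\mcs}{{\mathcal S}}
\newcommand{\mcb}{{\mathcal B}}
\newcommand{\mch}{{\mathcal H}}
\newcommand{\hg}{\hat\Gamma}
\newcommand{\bdr}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\maketitle

\begin{abstract}
We prove that the optimal bounds for the height and the speed of
irrotational Stokes waves, relative to the depth, are those of
solitary waves, and that the optimal bound for their steepness is
that of deep-water waves. We also show that the greatest height is a
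monotone function of the wavelength and of the depth. These results
follow from a comparison theorem which is valid for any vorticity.
When the vorticity is nonpositive, every Stokes wave can be
lengthened, at constant height, into a solitary wave on shallower
water.
\end{abstract}

\section{Introduction}

This article is concerned with how high and how fast a periodic
gravity wave of permanent form can be on water of given depth. The
question goes back to Stokes \cite{S}, Michell \cite{Mi} and McCowan
\cite{Mc}.

In a frame travelling with the wave, the water fills a domain $\Om$
between a bed $\mcb=\{y=b\}$ and a free surface
$\mcs=\{y=\eta(x)\}$. As in \cite{CoS,V1}, the motion is described by
a stream function $\psi$ such that
\begin{subequations}\label{pb}
\begin{align}
&\Delta\psi=-\gamma(\psi)\quad\text{in }\Om,\\
&\psi=B\quad\text{on }\mcb,\qquad \psi=0\quad\text{on }\mcs,\\
&|\nabla\psi|^2+2gy=0\quad\text{on }\mcs,\label{bern}\\
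&\psi_y<0\quad\text{in }\overline\Om.
\end{align}
\end{subequations}
Here $g>0$ is the acceleration of gravity, $\gamma$ is the vorticity
function and $B>0$ is the flux. The origin of $y$ has been chosen so
that the Bernoulli constant is zero. We regard $g$ and $\gamma$ as
given, and allow $B$ and $b$ to vary.

A \emph{Stokes wave} of wavelength $\lambda=2L$ is a solution which is
even and $2L$-periodic in $x$, with $\eta$ nonconstant and
nonincreasing on $[0,L]$. We write $q_c$ and $q_t$ for the values of
$|\nabla\psi|$ at the crest and at the trough. The \emph{height} of
the wave and the \emph{depth} of the water are
\be\label{Hd}
H=\eta(0)-\eta(L)=\frac{q_t^2-q_c^2}{2g},\qquad d=\eta(L)-b.
\ee
A \emph{solitary wave} is defined in the same way with $L=\infty$,
the flow being required to approach a parallel flow as
$|x|\to\infty$. In that case $q_t$ and $d$ are the surface speed and
the depth at infinity. When $\gamma\equiv0$ we also consider
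\emph{deep-water waves}. These are defined like Stokes waves, except
that $B=\infty$, $b=-\infty$ and $\nabla\psi\to(0,-c)$ as
$y\to-\infty$, for some $c>0$. The term Stokes wave is reserved for
finite depth.

In the irrotational case $\gamma\equiv0$, large waves of all three
kinds were constructed by Keady and Norbury \cite{KN2} and by Amick
and Toland \cite{AT1,AT2}. Their limits include extreme waves, for
which $q_c=0$ and the crest is a corner of $120^\circ$ \cite{AFT,P}.
The computations of Williams \cite{Wi} show the limiting value of
$H/d$ rising with the wavelength towards the solitary-wave value
$0.8332$, and that of $H/\lambda$ rising with the depth towards the
deep-water value $0.14106$. The fastest solitary wave is found
numerically to have Froude number about $1.294$ \cite{LF}. These
numbers are commonly used as limits for waves of every length and
depth. As far as we know, this has not been justified. The known
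general bounds \cite{KN1,Be,KK} compare a wave with parallel flows,
rather than with another wave.

For waves with vorticity, global existence theories are due to
Constantin and Strauss \cite{CoS}, Wheeler \cite{Wh}, and Kozlov and
Lokharu \cite{KL}. Varvaruca \cite{V1} proved that if $\gamma\le0$
then the pressure is nowhere less than atmospheric, and deduced that
on $\mcs$ the quantity $|\psi_y|$ is least at the crest. His result
supplies the compactness which we need below.

Our first result compares two Stokes waves with the same crest speed
and the same trough speed, and therefore the same height. Whatever
the vorticity and the amplitude, the longer wave is always on
shallower water. When $\gamma\le0$, we show that any Stokes wave can
be lengthened indefinitely with these two speeds held fixed, and that
a solitary wave is obtained in the limit. In the irrotational case
this identifies the optimal constants for the whole two-parameter
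family of Stokes waves with those of its two limiting families.

The proofs combine the sliding method \cite{BN} with the topology of
nodal domains in the plane. The closest earlier argument known to us
is Lokharu's proof of the convexity of extreme waves \cite{Lo}, which
studies the nodal set of one particular solution of the linearized
problem by dividing it by $\psi_x$. Lemma \ref{corner} is also in the
spirit of the theorem of Frank, Lenzmann and Silvestre \cite{FLS}
that a radial solution of certain nonlocal equations is trivial if it
vanishes at the origin, although the proof is different.

\section{The Main Results}

Throughout, $\gamma\in C^2(\bdr)$ and solutions are classical, with
$\eta\in C^3(\bdr)$ and $\psi\in C^3(\overline\Om)$. For solitary
waves, the convergence at infinity includes derivatives up to order
two. There is no restriction on the amplitude: the ratio $q_c/q_t$
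may be any number in $(0,1)$.

The comparison theorem requires no further assumption on the
vorticity.

\begin{theorem}\label{comp}
Consider two Stokes waves with the same vorticity function, the same
crest speed and the same trough speed. If $L_1<L_2$, then $B_1>B_2$
and $d_1>d_2$.
\end{theorem}

Amick and Toland \cite{AT2} obtained irrotational solitary waves as
limits of long periodic waves. In the next result the limit can be
taken starting from any given Stokes wave, the height is preserved,
and the depth varies monotonically.

\begin{theorem}\label{long}
Let a Stokes wave have half-period $L_0$, flux $B_0$ and depth $d_0$,
and suppose that $\gamma\le0$ on $[0,B_0]$. Then for every $L\ge L_0$
there is a Stokes wave of half-period $L$ with the same $\gamma$,
$q_c$ and $q_t$. Its depth $d(L)$ is determined by $L$, and is a
continuous and strictly decreasing function of $L$. Along a sequence
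$L_n\to\infty$ these waves converge locally to a solitary wave with
the same $\gamma$, $q_c$, $q_t$ and $H$, whose depth is
$\lim_{L\to\infty}d(L)\in(0,d_0)$.
\end{theorem}

We now turn to irrotational waves. Let
\[
a^*=\sup_{\text{solitary waves}}\frac Hd,\qquad
F^*=\sup_{\text{solitary waves}}\frac{q_t}{\sqrt{gd}},\qquad
\sigma^*=\sup_{\text{deep-water waves}}\frac H\lambda .
\]
These are the three constants whose computed values were quoted in
the Introduction.

\begin{theorem}\label{sharp}
Suppose that $\gamma\equiv0$. Then every Stokes wave satisfies
\be\label{three}
H<a^*d,\qquad q_t<F^*\sqrt{gd},\qquad H<\sigma^*\lambda .
\ee
None of the three constants can be replaced by a smaller one.
\end{theorem}

The mean depth exceeds $d$, and $|\nabla\psi|\le q_t$ throughout the
fluid, by (\ref{speed}) below. Hence (\ref{three}) remains true if
$d$ is replaced by the mean depth, and $q_t$ by the wave speed in
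either of Stokes' two senses. Any bound for solitary waves now
applies to all Stokes waves. For example, the result of Lokharu and
Weber \cite{LW} gives $F^*<1.38$, and so $H<0.953\,d$ by (\ref{Hd}).

The last result describes what happens between the two limiting
cases. For $\lambda,d>0$, let $\mch(\lambda,d)$ be the supremum of
the heights of irrotational Stokes waves of wavelength $\lambda$ and
depth $d$.

\begin{theorem}\label{mono}
Suppose that $\gamma\equiv0$. For every $\rho\in(0,1)$ and all
$\lambda,d>0$ there is a Stokes wave of wavelength $\lambda$ and
depth $d$ with $q_c/q_t=\rho$. Its height is determined by
$(\rho,\lambda,d)$, and is strictly increasing in $\lambda$ and in
$d$. The function $\mch$ is nondecreasing in each variable, and
\[
\lim_{\lambda\to\infty}\mch(\lambda,d)=a^*d,\qquad
\lim_{d\to\infty}\mch(\lambda,d)=\sigma^*\lambda .
\]
\end{theorem}

The inequalities (\ref{three}) pass, in non-strict form, to every
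extreme wave which is a limit of Stokes waves. We do not prove that
the supremum $\mch(\lambda,d)$ is attained by an extreme wave, and we
do not treat waves with several crests per period.

\section{Proofs of the Main Results}

We use the height function $h(x,p)$, $0\le p\le B$, defined by
$\psi(x,h(x,p))=p$. The function
\[
f(\xi,\zeta)=-\frac{1+\xi^2}{2\zeta}
\]
has a positive definite Hessian in the half-plane $\zeta<0$. Problem
(\ref{pb}) is equivalent to the conditions $h_p<0$, $h(x,B)=b$ and
\be\label{h}
\dv\big(Df(\nabla h)\big)=-\gamma(p)\quad\text{for }0<p<B,\qquad
f_\zeta(\nabla h)+gh=0\quad\text{on }p=0.
\ee
If $u_1,u_2$ satisfy (\ref{h}), then $w=u_1-u_2$ satisfies
\be\label{lin}
\dv(A\nabla w)=0\quad\text{for }0<p<B,\qquad
A_{12}w_x+A_{22}w_p+gw=0\quad\text{on }p=0,
\ee
where $A=\int_0^1D^2f(\nabla u_2+s\nabla w)\,ds$ is symmetric,
positive definite and of class $C^1$. The derivative $h_x$ satisfies
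(\ref{lin}) with $A=D^2f(\nabla h)$.

We consider (\ref{lin}) in rectangles $D=[0,L]\times[0,B]$, and once
in a half-strip, for which $L=\infty$. The edge $p=0$ is called the
\emph{top}, the edge $p=B$ the \emph{bottom}, and the other edges the
\emph{sides}. We put $O=(0,0)$ and $O'=(L,0)$.

A \emph{nodal domain} is a connected component of $\{w>0\}$ or of
$\{w<0\}$ in the closed set $D$. It is thus relatively open, and may
contain points of the edges. We say that $w$ is \emph{even at a side}
if its even extension across that side is a $C^2$ solution of
(\ref{lin}), where $A_{11},A_{22}$ have even and $A_{12}$ has odd
$C^1$ extensions. This is so if $u_1,u_2$ are even about that side.
The strong maximum principle, Hopf's lemma and unique continuation
give the following facts.

\begin{itemize}
\item[(a)] Suppose that $w$ vanishes at an interior point of $D$ or
of its top, and does not change sign near that point. Then
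$w\equiv0$.
\item[(b)] If $w$ and $\nabla w$ vanish along an edge, then
$w\equiv0$.
\item[(c)] A nodal domain which misses the top and the bottom meets a
side at which $w$ is not even. (If $L=\infty$, we assume here that
$w\to0$ as $x\to\infty$.)
\end{itemize}

For each of our waves, $h_x\le0$ on the top of a half-period, while
$h_x$ vanishes on the other edges and at infinity. The maximum
principle, (a) and Hopf's lemma show that
\be\label{hx}
h_x<0\quad\text{on }(0,L)\times[0,B),\qquad
h_{xp}>0\quad\text{on }(0,L)\times\{B\}\ \text{ if }B<\infty .
\ee

We say that $w$ has \emph{property} (S) if every bounded nodal domain
meets a side or the bottom.

\begin{lemma}\label{slide}
Let $u_1,u_2$ be horizontal translates of the height functions of two
waves with the same $\gamma$ and with fluxes at least $B$. Suppose
that, for each of them, $D$ lies between a crest and the next trough
to its right. Then $w=u_1-u_2$ has property {\rm(S)}.
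\end{lemma}

\begin{proof}
Suppose that a bounded nodal domain $K$ misses the sides and the
bottom. Interchanging $u_1$ and $u_2$ if necessary, we may assume
that $w>0$ in $K$. For $t>0$ let
\[
K_t=\{(x,p)\in K:\ x+t\le L,\ \ u_1(x+t,p)\ge u_2(x,p)\}.
\]
By (\ref{hx}), for $p<B$,
\be\label{seg}
u_1(x+t,p)\ge u_2(x,p)\quad\Longrightarrow\quad
w>0\ \text{ on }[x,x+t]\times\{p\}.
\ee
So if $(x,p)\in K_t$, then this segment lies in $K$. It follows that
$\tau=\sup\{t:K_t\ne\emptyset\}$ is positive and finite. Choose
$t_n\to\tau$ and points $(x_n,p_n)\in K_{t_n}$ which converge to some
$(x_0,p_0)$. Put
\[
I=[x_0,x_0+\tau]\times\{p_0\}\subset\overline K,\qquad
v(x,p)=u_1(x+\tau,p)-u_2(x,p).
\]
Then $v$ solves a problem of the form (\ref{lin}), and
$v(x_0,p_0)\ge0$. By the definition of $\tau$, $v\le0$ on
$K\cap\{x+\tau<L\}$. We claim that $v\equiv0$.

If $p_0<B$, then $I\subset K$ by (\ref{seg}), and so $I$ misses the
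sides. Hence $v\le0$ near $(x_0,p_0)$, and the claim follows from
(a).

If $p_0=B$, then $w=0$ on $I$, because $K$ misses the bottom. Since
$v(x_0,B)\ge0$, neither $u_1$ nor $u_2$ is strictly decreasing on
$I$. Thus both waves have flux $B$, and $u_1,u_2$ are equal to the
same constant on the bottom. Subtracting this constant from the
inequality which defines $K_{t_n}$, and dividing by $B-p_n$, we
obtain in the limit that $v_p(x_0,B)\le0$. The second part of
(\ref{hx}) now shows that $w_p<0$ on $I$. Therefore all points of $D$
near $I$ with $p<B$ belong to $K$. Again $I$ misses the sides, and
$v\le0$ near $(x_0,B)$. Since $v(x_0,B)=0$ and $v_p(x_0,B)\le0$,
Hopf's lemma and unique continuation prove the claim.

It follows that $w(x,p)=u_1(x,p)-u_1(x+\tau,p)>0$ for
$0\le x\le L-\tau$ and $p<B$. Then $K$ meets the left side, which is
a contradiction.
\end{proof}

The next lemma is where the equality of the crest speeds, or of the
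trough speeds, will be used.

\begin{lemma}\label{corner}
Let $w\not\equiv0$ be a solution of {\rm(\ref{lin})} which has
property {\rm(S)}, is even at the left side, and vanishes at $O$.
Then $w$ takes both signs in every neighbourhood of $O$, and no nodal
domain meets both the top and the left side. The same statement holds
for the right side and $O'$.
\end{lemma}

\begin{proof}
The first assertion is (a), applied to the even extension of $w$.

Suppose that a nodal domain $K_1$ meets the top and the left side.
Then $K_1$ contains a simple arc $\sigma_1$ which joins these two
edges, avoids the corners, and apart from its ends lies in the
interior of $D$. Let $G_1$ be the component of $D\setminus\sigma_1$
which contains $O$. It is bounded, and misses the bottom and the
right side. By the first assertion, $G_1$ meets a nodal domain $K_2$
whose sign is opposite to that of $K_1$. Since $K_2$ cannot meet
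$\sigma_1$, it is contained in $G_1$. It meets the left side by (S),
and the top by (c).

The construction can therefore be repeated indefinitely. It gives
nodal domains $K_n$, arcs $\sigma_n\subset K_n$, and sets
$G_1\supset G_2\supset\cdots$ with $K_{n+1}\subset G_n$ and
$\sigma_n\cap G_n=\emptyset$. In particular, the $K_n$ are distinct.

For $n\ge2$, let $\varphi_n$ be the multiple of $w\mathbf 1_{K_n}$
whose trace on the top has norm one in $L^2$. This is a Lipschitz
function. Using it as a test function in (\ref{lin}), we obtain
\[
\int_DA\nabla\varphi_n\cdot\nabla\varphi_n
=g\int_0^L\varphi_n(x,0)^2\,dx=g.
\]
Thus the $\varphi_n$ are supported in a fixed bounded set and are
bounded in $H^1$, while their traces are orthonormal. This
contradicts the compactness of the trace operator.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
For later use we allow either wave, or both, to be a deep-water wave
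if $\gamma\equiv0$. Let $h_1,h_2$ be the height functions, and let
$\ell=L_2-L_1$. Fix any finite $B$ with $0<B\le\min\{B_1,B_2\}$. We
shall prove that there are $x<x'$ in $[0,L_1]$ such that
\be\label{chain}
h_1(x,B)>h_2(x,B)\ge h_2(x'+\ell,B)>h_1(x',B).
\ee

In $D=[0,L_1]\times[0,B]$ we compare the waves twice, first with
their crests aligned and then with their troughs aligned:
\[
w(x,p)=h_1(x,p)-h_2(x,p),\qquad
\tilde w(x,p)=h_1(x,p)-h_2(x+\ell,p).
\]
Both functions have property (S), by Lemma \ref{slide}. The function
$w$ is even at the left side, and $\tilde w$ is even at the right
side. By (\ref{bern}), $w(O)=\tilde w(O')=0$. By (\ref{hx}),
$w\le\tilde w$, with strict inequality for $p<B$. In particular
$\tilde w(O)>0>w(O')$. Hence Lemma \ref{corner} applies to $w$ at $O$
and to $\tilde w$ at $O'$.

Choose disjoint, connected, relatively open neighbourhoods $U$ of $O$
and $U'$ of $O'$, such that $\tilde w>0$ in $U$ and $w<0$ in $U'$. By
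Lemma \ref{corner}, some positive nodal domain $P$ of $w$ meets $U$,
and some negative nodal domain $N$ of $\tilde w$ meets $U'$.

The set $P\cup U$ is connected, meets the top, and is contained in
$\{\tilde w>0\}$. By Lemma \ref{corner} for $\tilde w$, it misses the
right side. If $P$ also missed the bottom, then it would meet the
left side by (S) and the top by (c), contrary to Lemma \ref{corner}
for $w$. Hence $P$ contains a point $(x,B)$. In the same way,
$N\cup U'$ is contained in $\{w<0\}$ and misses the left side, and
$N$ contains a point $(x',B)$.

The sets $P\cup U$ and $N\cup U'$ are disjoint. The first contains a
path from $O$ to $(x,B)$, and the second contains a path from $O'$ to
$(x',B)$. Since these paths do not cross, $x<x'$. The inequalities
$w(x,B)>0>\tilde w(x',B)$ and the monotonicity of $h_2$ now give
(\ref{chain}).

For two Stokes waves, take $B=\min\{B_1,B_2\}$. By (\ref{chain}),
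$h_1(\cdot,B)$ is not constant, and so $B_1>B=B_2$. Moreover,
$b_2>h_1(x',B_2)>b_1$. Since the two troughs are at the same level,
$d_1>d_2$.
\end{proof}

For the proof of Theorem \ref{long} we need an infinitesimal version
of this argument. Let $h$ be a Stokes wave, let
$D=[0,L]\times[0,B]$, and let $A=D^2f(\nabla h)$. Consider the form
\be\label{form}
\mathcal Q(\varphi)=\int_DA\nabla\varphi\cdot\nabla\varphi
-g\int_0^L\varphi(x,0)^2\,dx
\ee
on the functions in $H^1(D)$ which vanish on the sides and the
bottom. Its spectrum relative to $L^2(D)$ is discrete. The lowest
eigenvalue is simple, and is the only one which has an eigenfunction
of one sign. By (\ref{hx}), this eigenvalue is $0$ and the
eigenfunction is $h_x$.

\begin{lemma}\label{kernel}
Let $w$ solve {\rm(\ref{lin})} with $A=D^2f(\nabla h)$. Suppose that
$w$ is even at both sides, that $w(O)=w(O')=0$, and that $w(\cdot,B)$
is monotone on $[0,L]$. Then $w\equiv0$.
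\end{lemma}

\begin{proof}
Suppose that $w\not\equiv0$. If a nodal domain $K$ missed the sides
and the bottom, then we would have $\mathcal Q(w\mathbf 1_K)=0$. So
$w\mathbf 1_K$, and hence $w$, would be a multiple of $h_x$. Then
$w=w_x=0$ on the left side, contrary to (b). Thus $w$ has property
(S).

A nodal domain which misses the bottom meets a side by (S) and the
top by (c), and Lemma \ref{corner} excludes this. So every nodal
domain meets the bottom. Since $w(\cdot,B)$ is monotone, there is at
most one nodal domain of each sign.

By (b) and the boundary conditions, $w$ does not vanish identically
on the top or on either side. A nodal domain which meets the top
joins it to the bottom, and misses both sides by Lemma \ref{corner}.
The other nodal domain must therefore join the two sides. This is
impossible, since the two domains are disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{long}]
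Let $J$ be the set of half-periods of Stokes waves with the given
$\gamma$, $q_c$ and $q_t$.

\medskip\noindent\emph{Step 1: $J$ is open.}
Write $h(x,p)=b+k(x/L,p/B)$. Here $k$ belongs to the space of
$C^{2,\alpha}$ functions on $\bdr\times[0,1]$, for a fixed
$\alpha\in(0,1)$, which are even and $2$-periodic in the first
variable and vanish on $\bdr\times\{1\}$. We regard (\ref{h}),
together with
\be\label{ends}
h(0,0)=-q_c^2/2g,\qquad h(L,0)=-q_t^2/2g,
\ee
as a system for $(k,b,B)$ with parameter $L$. The linearization of
(\ref{h}) with respect to $k$ is an elliptic problem with oblique and
Dirichlet boundary conditions, and is Fredholm of index zero. Two
scalar unknowns and two scalar equations have been added, so the full
linearization also has index zero.

Let $(\dot k,\dot b,\dot B)$ be in its kernel at a Stokes wave. The
corresponding variation of $h$ at fixed $(x,p)$ is
\[
w=\dot b+\dot k(x/L,p/B)-(\dot B/B)\,p\,h_p .
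\]
It solves (\ref{lin}) with $A=D^2f(\nabla h)$, is even at both sides,
and vanishes at $O$ and $O'$. Moreover,
$w(x,B)=\dot b-\dot Bh_p(x,B)$ is monotone by (\ref{hx}). Lemma
\ref{kernel} gives $w\equiv0$. Since $h_p(\cdot,B)$ is not constant,
$\dot b=\dot B=0$, and then $\dot k=0$.

The implicit function theorem now provides a continuous family of
solutions for all nearby $L$. They belong to $C^{3,\alpha}$ by
elliptic regularity. For each of them, $h_x$ is an eigenfunction of
(\ref{form}) with eigenvalue $0$. The second eigenvalue remains
positive, by continuity, and so $h_x$ has one sign in $D$. By
(\ref{ends}) this sign is negative. Hence these solutions are Stokes
waves, and $J$ is open.

By Theorem \ref{comp}, the depth of any Stokes wave with the given
$\gamma,q_c,q_t$ and a nearby half-period $L$ lies between the depths
of the members of this family with half-periods $L\pm\varepsilon$,
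for all small $\varepsilon>0$. Thus $d(L)$ is well defined,
continuous and strictly decreasing on $J$.

\medskip\noindent\emph{Step 2: estimates.}
Consider one of these waves with $L>L_0$. By Theorem \ref{comp},
$B<B_0$, and so $\gamma\le0$ on $[0,B]$. Let
$\hg(s)=\int_0^s\gamma$, and put
\[
\Pi=\tfrac12|\nabla\psi|^2+\hg(\psi),\qquad
\vartheta=\arctan(\psi_x/\psi_y).
\]
Differentiation gives
$\nabla\Pi=|\nabla\psi|^2(\vartheta_y,-\vartheta_x)$. Hence
$\dv(|\nabla\psi|^{-2}\nabla\Pi)=0$ in $\Om$, and $\Pi_y=0$ on
$\mcb$. This yields the known fact (compare \cite{V2}) that $\Pi$
takes its extreme values on $\mcs$. Therefore
\be\label{speed}
q_c^2\le q_c^2-2\hg(\psi)\le|\nabla\psi|^2\le q_t^2-2\hg(\psi)
\quad\text{in }\overline\Om .
\ee

Since $\gamma\le0$ on $[0,B]$, Theorems 2.1 and 2.2 of \cite{V1} show
that $|\psi_y|\ge q_c$ on $\mcs$. Hence $|\eta'|\le q_t/q_c$, and by
the maximum principle $|h_x|\le q_t/q_c$ everywhere. As
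$|\nabla\psi|^2=(1+h_x^2)/h_p^2$, it follows that $\nabla h$ lies in
a fixed compact subset of $\{\zeta<0\}$. Integrating $h_p$ along
$x=0$, we also find that
\be\label{flux}
H+d\le B/q_c ,
\ee
so $B$ is bounded away from zero.

Problem (\ref{h}) is thus uniformly elliptic and uniformly oblique.
The standard H\"older gradient estimates and Schauder estimates (see
\cite{CoS,Wh} for this problem) bound $\nabla h$ in $C^{2,\alpha}$.
These estimates are local, and so are independent of $L$. A limit of
such waves with bounded $L$ satisfies (\ref{ends}), and is therefore
a Stokes wave. Thus $J\cap[L_0,\infty)$ is closed, and by Step 1 it
equals $[L_0,\infty)$.

\medskip\noindent\emph{Step 3: the solitary wave.}
It follows from (\ref{h}) and $h_x(x,B)=0$ that the quantity
\[
E(h)=\int_0^B\big(f(\nabla h)-h_xf_\xi(\nabla h)-\gamma(p)h\big)\,dp
-\frac g2\,h(x,0)^2
\]
is independent of $x$. Let $h_n$ be waves as above with
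$L_n\to\infty$. By Step 2, after passing to a subsequence, $B_n$,
$b_n$ and $E(h_n)$ have limits $B>0$, $b$ and $E$. Also, after
rescaling $p$, the functions $h_n$ and $h_n(\cdot+L_n,\cdot)$
converge locally in $C^3$ to even solutions $h^c$ and $h^t$. For
$x>0$ the first is nonincreasing and the second is nondecreasing.
Hence each converges, as $|x|\to\infty$, to a parallel flow with the
same values of $B$, $b$ and $E$.

We claim that there is only one such flow. Any such flow has the form
\[
Z_\mu(p)=b+\int_p^B\big(\mu-2\hg(s)\big)^{-1/2}\,ds,
\]
where $\mu>0$ is a zero of the strictly convex function
$m(\mu)=\mu/2+gZ_\mu(0)$. If $m$ has two zeros, then $m<0$ between
them. An integration by parts shows that there
\[
\frac{d}{d\mu}E(Z_\mu)=-m(\mu)\,\partial_\mu Z_\mu(0)<0 .
\]
So the two zeros give different values of $E$, which proves the
claim.

Let $Z$ denote this flow. Then $h^t\le Z$. Kozlov, Lokharu and
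Wheeler \cite{KLW} proved that, for any vorticity, a nontrivial
solution of (\ref{pb}) which tends to the same parallel flow at
$\pm\infty$ is supercritical and is a wave of elevation. Hence
$h^t\equiv Z$, and $Z(0)=-q_t^2/2g$. Since $h^c(0,0)=-q_c^2/2g$, the
function $h^c$ is a solitary wave with speeds $q_c$ and $q_t$. Its
depth is $Z(0)-b=\lim d(L_n)$, which is positive.
\end{proof}

In the remaining proofs $\gamma\equiv0$. The problem is then
invariant when lengths are multiplied by $s$ and speeds by
$s^{1/2}$. We use the following consequence of the classical
existence theory.

\begin{itemize}
\item[(E)] Whenever $0<q_c<q_t$, there are a Stokes wave and a
deep-water wave with crest speed $q_c$ and trough speed $q_t$.
\end{itemize}

\noindent Indeed, in finite and in infinite depth there is a
connected set of such waves which bifurcates from a uniform stream,
where $q_c/q_t=1$, and on which $q_c/q_t$ takes arbitrarily small
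values \cite{KN2,AT2,T}. So (E) follows by continuity and scaling.

\begin{proof}[Proof of Theorem \ref{sharp}]
Theorem \ref{long} associates with any Stokes wave a solitary wave
with the same $H$ and $q_t$ and a smaller depth. This proves the
first two inequalities in (\ref{three}).

Fix $q_c$ and $q_t$. By (E) and the preceding proof,
$J=(L_-,\infty)$ for some $L_-\ge0$. Take a deep-water wave with
these speeds, and let $L_\infty$ be its half-period. Suppose that
some Stokes wave with these speeds had half-period $L_1<L_\infty$.
Then (\ref{chain}) with $B=B_1$ would show that its bed is not flat.
Hence $L_-\ge L_\infty$, so that $L>L_\infty$ for all $L\in J$. This
proves the third inequality.

\medskip\noindent\emph{Optimality of $a^*$ and $F^*$.}
It suffices to show that two solitary waves with the same $q_c$ and
$q_t$ have the same depth. For then, by (E) and Theorem \ref{long},
the values of $H/d$ and $q_t/\sqrt{gd}$ for any solitary wave are
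limits of their values for Stokes waves.

Choose units in which $g=q_t=1$. Both height functions then tend to
$Z(p)=-\frac12-p$, and $B_i=d_i<1$ because solitary waves are
supercritical \cite{KLW}. Suppose that $B_1<B_2$, and consider
$w=h_1-h_2$ in $D=[0,\infty)\times[0,B_1]$. By (\ref{hx}), $h_2>Z$ in
$D$, and so $w<0$ on the bottom. Since $w(O)=0$, Lemmas \ref{slide}
and \ref{corner} show that $w$ has a positive nodal domain $K$. It
misses the bottom and, by (c), meets the top. By Lemma \ref{corner}
it misses the left side. The proof of Lemma \ref{slide} now gives a
contradiction, even if $K$ is unbounded, provided that $\tau<\infty$
and that the points $(x_n,p_n)$ can be chosen in a bounded set.

To verify this, let $v_t=h_1(\cdot+t,\cdot)-h_2$ for $t>0$. Then
$v_t\le w$, and $v_t$ solves (\ref{lin}) with a matrix $A$ such that
$A\to\mathrm{Id}$ and $\nabla A\to0$ as $x\to\infty$, uniformly in
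$t$. Fix $\beta\in(B_1,1)$, and take $\varepsilon>0$ so small that
$\varphi(p)=\beta-p-\varepsilon p^2$ is positive on $[0,B_1]$. There
is $X$, independent of $t$, such that for $x>X$
\[
\dv(A\nabla\varphi)<0,\qquad
A_{22}\varphi_p+\varphi<0\quad\text{on }p=0 .
\]
Hence $v_t/\varphi$ has no positive local maximum with $x>X$. Since
$v_t\to0$ at infinity, every component of $\{v_t>0\}$ meets
$\{x\le X\}$.

For $0<t<\tau$, some component of $\{v_t>0\}$ meets $K$, and is
therefore contained in $K_t$. So $K_t$ meets $\{x\le X\}$. Finally,
$h_2-Z$ has a positive lower bound on $D\cap\{x\le X\}$, so $v_t<0$
there for large $t$. Thus $\tau<\infty$, as required.

\medskip\noindent\emph{Optimality of $\sigma^*$.}
Let $L\downarrow L_-$. Since $\gamma\equiv0$, the estimates of Step 2
hold for all $L\in J$, whatever the size of $B$. As $L_-\notin J$, it
follows that $B\to\infty$. Since $B\le q_td$ by (\ref{speed}),
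\be\label{deep}
d(L)\to\infty\quad\text{as }L\downarrow L_- .
\ee
A subsequence of the waves converges locally to a solution on
infinite depth. Its stream function is harmonic and periodic,
$\nabla\psi$ is bounded, and $\psi_y$ is bounded away from zero. It
is therefore a deep-water wave, with speeds $q_c,q_t$ and half-period
$L_-$. It remains to show that all deep-water waves with these speeds
have the same half-period, for then the steepness of each of them is
a limit of steepnesses of Stokes waves.

Suppose that two of them have $L_1<L_2$, and put $\kappa_i=\pi/L_i$.
Expanding the stream functions in Fourier series below the troughs,
we find that, as $p\to\infty$,
\[
h_i(x,p)=y_i-\frac p{c_i}
+\beta_ie^{-\kappa_ip/c_i}\cos\kappa_ix+O(e^{-2\kappa_ip/c_i}),
\]
where $\beta_i>0$ by (\ref{hx}). Now (\ref{chain}) holds for every
$B>0$, with $x$ and $x'$ depending on $B$. It implies first that
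$c_1=c_2=:c$. It then implies that, for some constants $C,\delta>0$
and all large $B$,
\[
Ce^{-\kappa_1B/c}\ge h_1(x,B)-h_1(x',B)
\ge h_2(x,B)-h_2(x+\ell,B)\ge\delta e^{-\kappa_2B/c}.
\]
This is impossible, since $\kappa_1>\kappa_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mono}]
Fix $q_c$ and $q_t$ with $q_c/q_t=\rho$, and let
$H_0=(q_t^2-q_c^2)/2g$. The Stokes waves with speed ratio $\rho$ are
precisely the dilations of those with speeds $q_c$ and $q_t$. By
Theorem \ref{long} and (\ref{deep}), the map $L\mapsto2L/d(L)$ is an
increasing bijection from $J$ onto $(0,\infty)$. Given $\lambda$ and
$d$, there is thus exactly one $L\in J$ with $2L/d(L)=\lambda/d$. So
a wave with the prescribed $(\rho,\lambda,d)$ exists, and its height
is
\[
H_\rho(\lambda,d)=\frac{H_0\,d}{d(L)}=\frac{H_0\,\lambda}{2L}.
\]
Since $L$ increases strictly with $\lambda/d$, the first expression
is strictly increasing in $\lambda$, and the second is strictly
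increasing in $d$.

It follows that $\mch=\sup_\rho H_\rho$ is nondecreasing in each
variable. It is also homogeneous of degree one. Hence
$\lim_{\lambda\to\infty}\mch/d$ and $\lim_{d\to\infty}\mch/\lambda$
are the suprema of $H/d$ and $H/\lambda$ over all Stokes waves. By
Theorem \ref{sharp}, these are $a^*$ and $\sigma^*$.
\end{proof}

\end{document}
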